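\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wk}[1]{{:}#1{:}}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{Coupled quartic oscillators in an external field and the critical temperature of a spatial array of Ginzburg-Landau chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The critical temperature of a 3D array of Ginzburg-Landau chains is obtained for large inter-chain coupling $D$, rigorously and without a mean field approximation. It grows like $\sqrt D$. We find its first two corrections, with a relative error $O(D^{-2+\eta})$ for every $\eta>0$. The formula follows from a theorem on the 3D lattice $\f^4$ model: as the mesh $\e$ tends to zero, the renormalized critical mass converges to a universal constant, with an error $O(\e^{1-\eta})$.
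\end{abstract}

\section{Introduction}

Arrays of Ginzburg-Landau chains are standard models of structural and ferroelectric transitions in anisotropic solids. A single chain never orders, so the basic question is how the critical temperature $T_c$ depends on the coupling $D$ between chains.

The transfer matrix method reduces one chain to a quantum quartic oscillator \cite{SSF}. When the neighboring chains are replaced by a mean field \cite{SIP}, one needs only the ground state energy of this oscillator in an external field. Barsan \cite{Barsan} used an ansatz for that energy and expressed $T_c$ through the Lambert function. His mean field equation covers planar and spatial arrays, which differ only in the number of neighbors. The formula was proposed for every coupling, and it grows linearly when the coupling is large.

For a spatial array, large $D$ is a continuum limit, in which the system approaches the $\Phi^4_3$ field theory. Renormalized perturbation theory predicts that the critical mass, after one- and two-loop subtractions, has a finite limit. This prediction underlies the Monte Carlo extrapolations of Arnold and Moore \cite{AM} and the analysis of Pelissetto and Vicari \cite{PV}. Okuda \cite{Okuda} recently calculated the lattice corrections in Symanzik's effective theory, where they begin at first order in the mesh. On the rigorous side, infrared bounds \cite{FSS} give an ordered region and skeleton inequalities \cite{BFS} give a disordered one, but the gap between them does not close. The convergence of lattice approximations at fixed parameters, as in \cite{HM}, does not locate an infinite volume critical point. We know of no published proof that the 3D lattice critical point converges.

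In this paper we prove that it converges, with an error $O(\e^{1-\eta})$. For the spatial array, in reduced units, this gives
\begin{equation}\label{main}
\frac{\sqrt D}{T_c}=3w-\frac{\ln D+\kappa}{8\pi^2wD}+O(D^{-2+\eta}),\qquad D\to\infty,
\end{equation}
for every $\eta>0$, where
\[
w=\int_{[-\pi,\pi]^2}\frac{d^2q}{(2\pi)^2}\,\frac1{2\sqrt{4-2\cos q_1-2\cos q_2}} .
\]
The constant $\kappa$ is expressed in (\ref{kappa}) through the universal critical mass. In particular, the linear growth predicted in \cite{Barsan} does not occur in the spatial array.

As in \cite{Barsan}, the central object is the change of the ground state energy in an external field, here for the whole array. We show that this quantity, at a field equal to a power of $\e$, already locates the critical point. We then halve one mesh continuously and compensate the effect by small changes of the mass and of the quartic coupling. The comparison of critical points through derivatives in two parameters goes back to Aizenman and Grimmett \cite{AG}. The criterion for order rests on inequalities of Lebowitz \cite{Leb} and of Aizenman, Barsky and Fern\'andez \cite{ABF}.

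The paper is organized as follows. Section 2 defines the models and states the convergence theorem. Section 3 gives the criterion for order in a small field. Section 4 estimates the effect of the field on short distance correlations. Section 5 proves the theorem and evaluates $T_c$. Section 6 contains the conclusions.

\section{Arrays of anharmonic chains}

The chains $u_n(x)$, $n\in\mathbb Z^2$, have the weight $e^{-H/T}$, with
\begin{equation}\label{H}
H=\sum_n\int dx\Big[\frac12u_n'^2-\frac12u_n^2+\frac14u_n^4\Big]+\frac D2\sum_{\av{nn'}}\int dx\,(u_n-u_{n'})^2 .
\end{equation}
After the change $u\to\sqrt T\,u$, the temperature multiplies only the quartic term. By the Griffiths inequalities, the temperatures with spontaneous polarization therefore form an interval. Its upper end is $T_c$.

We embed (\ref{H}) in a larger family. Let $\cL=a_1\mathbb Z\times a_2\mathbb Z\times a_3\mathbb Z$ and $\e=\max a_i$. We always assume that the two largest meshes are at least $\e/2$; the smallest is unrestricted. The symbol $\int dx$ denotes the sum over sites times the volume $v$ of a site. Kernels and their product $*$ refer to this measure. Let $A$ be minus the nearest neighbor Laplacian, with symbol $\sum_i\omega_i$, where $\omega_i=2(1-\cos a_ik_i)/a_i^2$. On a torus $\Lambda$ the action is
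\begin{equation}\label{S}
S=\int dx\Big[\frac12\f A\f+\frac\nu2\f^2+\frac\lambda4\f^4-h\f\Big],\qquad \frac12\le\lambda\le2 .
\end{equation}
On the infinite lattice, put $C_s=(A+s)^{-1}$ and
\[
c(s)=C_s(x,x),\quad J(s)=\int C_s(x,y)^2dy=-c'(s),\quad I(s)=\int C_s(x,y)^3dy .
\]
The renormalized mass $r$ is defined by
\begin{equation}\label{r}
\nu=r-3\lambda c(1)+6\lambda^2I(1).
\end{equation}
We write
\[
P(r,h)=|\Lambda|^{-1}\ln(Z_h/Z_0),\qquad M=\partial_hP=\av{\f_x},
\]
and use the same letters for the thermodynamic limits. The critical mass $r_c$ is the supremum of the $r$ for which $\lim_{h\downarrow0}P/h>0$ in infinite volume.

We also allow $a_1=0$, which means continuous chains. Then $P$ is the amount by which the field lowers the ground state energy, per unit area, of a planar lattice of coupled quantum quartic oscillators. The substitution $X=(T/D)x$, $u=(T/D)\f$ turns (\ref{H}) into this model, with
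\begin{equation}\label{scale}
a_1=0,\quad a_2=a_3=\e=TD^{-3/2},\quad\lambda=1,\quad\nu=-D^2/T^2 .
\end{equation}

\begin{theorem}\label{thm}
Let $\lambda=1$. There is a real constant $r_*$ such that, for every $\eta>0$,
\[
r_c=r_*+O(\e^{1-\eta}),\qquad\e\to0,
\]
uniformly over all the lattices above, including $a_1=0$.
\end{theorem}

Until Section 5 all meshes are positive. We write $\f(f)=\int f\f$. The following known facts hold for $h\ge0$.

\begin{itemize}
\item[(i)] The Griffiths (GKS), FKG and GHS inequalities and the Lee-Yang theorem \cite{SG,GJ}. In particular, $M$ increases with $h$ and decreases with $r$, and $\partial_hM\le M/h$ and $M/2\le P/h\le M$. For $h>0$, $M$ has a thermodynamic limit.
\item[(ii)] The Gaussian inequalities \cite{Newman}, with a ghost spin for the field: $\av{\f(f)^{2n}}\le(2n-1)!!\av{\f(f)^2}^n$ for $f\ge0$, and $\av{\f_x^3}\le3\av{\f_x^2}M$.
\item[(iii)] The infrared bound \cite{FSS}: on functions of mean zero, the truncated two-point function is at most $A^{-1}$. It requires only that the reflections through the midpoints of bonds be symmetries of the ferromagnetic couplings.
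\item[(iv)] For a translation invariant Ising ferromagnet on a torus, with magnetization $m$ and susceptibility $\chi=\partial m/\partial(\beta h)$, one has $m\le\beta h\chi+m^3+m^2\beta\,\partial_\beta m$ \cite{ABF}.
\end{itemize}

Integration by parts gives
\begin{equation}\label{SD}
h=\nu M+\lambda\av{\f_x^3},\qquad
\av{(A\f+\nu\f+\lambda\f^3-h)_x\,\f_y}=\delta(x,y).
\end{equation}
Let $0<h\le1$ and $k=\nu+\lambda\av{\f_x^2}$. By GKS, $kM\le h$ and $(A+k)\av{\f\f_y}\le\delta+hM$. If $k\ge1$, this gives $\av{\f_x^2}\le c(1)+1$. Otherwise $\lambda\av{\f_x^2}\le1+|\nu|$. Since $c(1)\lesssim1/\e$, we obtain, using (ii) for the second bound,
\begin{equation}\label{crude}
\av{\f_x^2}\lesssim1/\e+|r|,\qquad h\lesssim(1/\e+|r|)M .
\end{equation}

\section{The array in a small external field}

For an observable $O$, let $[O]=\av O_h-\av O_0$. If $O$ contains $h$ explicitly, $h$ is set to zero in the second term. Put
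\[
\Delta(x,y)=[\f_x\f_y],\qquad\Delta_0=\Delta(x,x)=-2\,\partial_rP .
\]
From (\ref{SD}),
\begin{equation}\label{AD}
A_x\Delta(x,y)=hM-\nu\Delta(x,y)-\lambda[\f_x^3\f_y].
\end{equation}

Take independent copies $\f$, $\f'$ with fields $h$, $0$, and let $\f^\pm=(\f\pm\f')/2$. Their joint single site potential is even in $\f^+$ and in $\f^-$ separately. Given all the moduli $|\f^\pm_x|$, the signs of $\f^+$ and of $\f^-$ are thus two independent Ising ferromagnets in nonnegative fields.

\begin{lemma}\label{dom}
Let $Y_i=\f(f_i)+c_ih$, with $f_i,c_i\ge0$ and $\av{Y_i^2}_h\le b_i^2$. For even $n$ and any $\Theta,p\ge1$,
\[
0\le[Y_1\cdots Y_n]\lesssim\Theta\sum_{i<j}[Y_iY_j]\prod_{k\ne i,j}b_k+\Theta^{-p}\prod_kb_k ,
\]
with a constant depending only on $n$ and $p$.
\end{lemma}

\begin{proof}
Let $Y_i^\pm=\f^\pm(f_i)+c_ih/2$, and let $Y_U^\pm$ be their product over $i\in U$. The difference to be estimated is $2\sum_{|U|\text{ odd}}E\,Y^+_UY^-_{U^c}$.

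Let $\hat E$ be the expectation given the moduli and the random cluster configurations \cite{ES} of both Ising systems, each with a ghost site. A product of signs has conditional expectation $1$ if each cluster without the ghost contains an even number of its factors, and $0$ otherwise. In an odd product with expectation $1$, some factor is connected to the ghost, and removing it leaves the expectation equal to $1$. Hence, for odd $|U|$,
\[
0\le\hat EY^\pm_U\le\sum_{i\in U}\hat EY_i^\pm\;\hat EY^\pm_{U\setminus i}.
\]
Each term is thus bounded by a sum of expectations $E\,XV$, with $X=\hat EY_i^+\hat EY_j^-\ge0$ and $EX\le[Y_iY_j]/2$. By (ii), all $L^q$ norms of $V$ are $\lesssim\prod_{k\ne i,j}b_k$, and those of $X$ are $\lesssim b_ib_j$. Split according to whether $V$ exceeds $\Theta\prod_{k\ne i,j}b_k$, and use Markov's inequality.
\end{proof}

\medskip\noindent\textbf{A criterion for order}

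\begin{lemma}\label{crit}
In infinite volume the following statements hold.

(a) If $r<r_c$ and $h>0$, then $P(r,h)\ge\frac h2\sqrt{r_c-r}$.

(b) Let $\e$ be small, $|r|\le1/\e$ and $0<h\le\e^{200}$. If $P(r,h)>h^{21/20}$, then $r_c\ge r-2h^{1/20}$.
\end{lemma}

\begin{proof}
We first transfer (iv) to (\ref{S}). Following \cite{SG}, replace $\f_x$ by $\alpha$ times a sum of $n$ Ising spins, where $\alpha^4=1/(3\lambda vn^3)$. The logarithm of the Ising weight is then $\sum_x\f_x^2/(2n\alpha^2)$ plus terms whose coefficients stay bounded as $n\to\infty$. We have $m=M/(\alpha n)$ and
\[
\beta\partial_\beta M=-\frac{\partial_rM}{n\alpha^2v}+O(1).
\]
Multiplying (iv) by $\alpha n$ and letting $n\to\infty$ gives
\[
M\le h\,\partial_hM-3\lambda M^2\partial_rM .
\]
As in \cite{ABF}, divide by $hM$ and integrate over $[r,r_1]\times[h_1,h]$. In the thermodynamic limit,
\[
(r_1-r)\ln\frac h{h_1}\le(r_1-r)\ln\frac{M(r,h)}{M(r_1,h_1)}+3M(r,h)^2\ln\frac h{h_1}.
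\]
Therefore, if $M(r_1,h_1)\ge h_1^{1/20}$ along a sequence $h_1\to0$, then
\begin{equation}\label{mf}
M(r,h)^2\ge(r_1-r)/4\qquad\text{for all }r<r_1,\ h>0 .
\end{equation}
This applies to every $r_1<r_c$, and proves (a).

For (b) we show, in the range $|r|\le1+1/\e$, that
\begin{equation}\label{iter}
P(r,h)>h^{21/20}\quad\Longrightarrow\quad P(r-h^{1/20},h')>h'^{\,21/20},\qquad h'=h^{5/4}.
\end{equation}
Iterating this gives the hypothesis of (\ref{mf}) at $r_1=r-2h^{1/20}$, and (b) follows.

Work on a large torus and put $\Theta=h^{-1/100}\ge\e^{-2}$. By (\ref{crude}), $b^2:=\av{\f_x^2}_h$ and $|\nu|$ are $O(\sqrt\Theta)$. Since $0\le P\le h\Theta$, there is a mass in $[r-h^{1/20},r]$ at which
\[
\Delta_0\le2\Theta h^{19/20},\qquad M\ge h^{1/20}.
\]
We fix this mass.

\emph{Step 1: neighboring points.} By (\ref{AD}) and Lemma \ref{dom}, the positive function $u=\Delta(\cdot,y)+\Delta_0+h^2$ satisfies $(A+\Theta^2)u\ge0$. So $u(y)\ge u(x)\,E_ye^{-\Theta^2t_x}$, where $t_x$ is the hitting time of $x$ for the walk generated by $-A$.

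Let $x-y$ lie along axis $i$ and consist of at most $\lceil1/(\Theta a_i)\rceil$ meshes. A coordinate with mesh at least $1/\Theta$ stays at its target throughout the time interval $[\Theta^{-2},2\Theta^{-2}]$ with probability $\gtrsim1$ if it need not move, and $\gtrsim\Theta^{-2}$ if it must jump once. At most one coordinate has a smaller mesh. It is a 1D walk, and visits its target during that interval with probability $\gtrsim1$. The coordinates are independent, so
\[
\Delta(x,y)\lesssim\Theta^2u(y)\lesssim\Theta^3h^{19/20}.
\]

\emph{Step 2: distant points.} Let $\sigma=\operatorname{sign}\f_0$, $g(x)=\av{\sigma\f_x}_h$ and $g'(x)=\av{\sigma\f_x}_0$. We use Lebowitz's inequality \cite{Leb} in the form
\begin{equation}\label{leb}
|g(x)g'(y)-g(y)g'(x)|\le\Delta(x,y).
\end{equation}
To check it, note that the left side is $2|E\,\sigma\sigma'(\f_x^-\f_y^+-\f_x^+\f_y^-)|$ and the right side is $2E(\f_x^-\f_y^++\f_x^+\f_y^-)$. The factor $\sigma\sigma'$ depends only on the moduli $|\f_0^\pm|$. Given the moduli, both products have nonnegative expectation.

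The expectation of $\sigma$ given $|\f|$ is nonnegative. Truncating $|\f_0|$ at $\Theta b$ and using (ii) therefore gives $\av\sigma_h\ge M/(2\Theta b)$. By FKG, $g\ge M^2/(2\Theta b)$. Also $\Delta_0\le b^2/4$. Hence (ii) and H\"older's inequality give $\av{|\f_0|}_0\ge b/2$, so that $g'(0)/g(0)\ge1/2$.

By (\ref{leb}), one move of the kind used in Step 1 changes $g'/g$ by $O(\Theta^7h^{3/4})$. Any point with $|x|\le h^{-1/2}$ is reached in $O(\Theta h^{-1/2})$ moves, and $\Theta^8h^{1/4}$ is small. Thus $g'/g\ge1/4$ at these points, and by GKS
\[
\av{\f_0\f_x}_0\ge\av{|\f_0|}_0\,g'(x)\ge\frac{M^2}{16\Theta}\ge m_1^2,\qquad m_1=\tfrac14h^{11/200}.
\]

\emph{Step 3: a smaller field.} Let $Q$ be a box of diameter at most $h^{-1/2}$ and volume $|Q|\gtrsim h^{-3/2}$, and let $\bar\f$ be the average of $\f$ over $Q$. Apply a field $t/|Q|$ in $Q$ only. By GKS,
\[
\partial_t\av{\bar\f}=\av{\bar\f^2}-\av{\bar\f}^2\ge m_1^2-\av{\bar\f}^2,
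\]
so $\av{\bar\f}\ge m_1\tanh(m_1t)$. Take $t=h'|Q|$, for which $m_1t$ is large. By GKS, the magnetization in the uniform field $h'$ is at least $m_1/2$. Then $P\ge h'm_1/4\ge2h'^{\,21/20}$, since $11/200<1/16$. Monotonicity in $r$ gives (\ref{iter}).
\end{proof}

\section{Short distance correlations on a dimerized lattice}

Permute the axes so that $a_3=\e$. Split every site of $\cL$ into a dimer of two sites, each of volume $v/2$. Along the third axis let the gaps be alternately $\tau\e$, inside a dimer, and $(1-\tau)\e$, with $0<\tau\le1/2$. The third component of $A\f$ at $x$ is now
\[
\frac2\e\sum_{x'}\frac{\f_x-\f_{x'}}{\text{gap}(x,x')},
\]
summed over the two neighbors on this axis. For $\tau\to0$ we recover $\cL$. For $\tau=1/2$ we get the lattice $\cL'$ in which $a_3$ is halved.

The model is ferromagnetic, all its sites are equivalent, and reflections through midpoints of bonds are symmetries. So (i)--(iii), (\ref{SD})--(\ref{AD}) and Lemma \ref{dom} still apply. The functions $c,J,I$, and with them (\ref{r}), now depend on $\tau$. A dot denotes $\partial_\tau$.

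Let $|x-y|$ be the distance in $\cL$ between the dimers of $x$ and $y$, and put $\rho=\rho_{xy}=|x-y|+\e$. A \emph{step} moves a site $x$ to a site $x'$ with $|x-x'|\le\e$. The resulting change of a function is denoted by $\delta$. Two sites are joined by $O(\rho/\e)$ steps. A bar over a kernel denotes the average of both variables over their dimers.

\medskip\noindent\textbf{The free propagator}

Inverting a $2\times2$ matrix gives the Fourier transform of $C_s$:
\begin{equation}\label{symbol}
\hat C_s=\frac1{E+\omega_3+\beta E^2/2}\begin{pmatrix}1+\beta E&\zeta^*\\ \zeta&1+\beta E\end{pmatrix},
\end{equation}
where $E=s+\omega_1+\omega_2$, $\beta=\e^2\tau(1-\tau)/2$ and $\zeta=1-\tau+\tau e^{i\e k_3}$.

Let $s=m^2\le\e^{-2}$ and $q=|k|+m$. For $|k|\lesssim1/\e$, the entries are $O(q^{-2})$. Their changes under a step and their $\tau$-derivatives are $O(\e/q)$. The $\tau$-derivative of their mean is $O(\e^2)$, because $\partial_\tau\operatorname{Re}\zeta=O(\e^2q^2)$. Each $k$-derivative adds a factor $O(1/q)$.

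Larger momenta occur along one axis only. There the entries are $O(k^{-2})$, and their $\tau$-derivatives are
\[
O\big(\e^2/(1+\tau\e^2k^2)\big)=O\big(\tau^{-3/4}\e^2|\e k|^{-3/2}\big).
\]
Both bounds are integrable along that axis, and each $k$-derivative adds a factor $O(\e)$. A dyadic decomposition and integration by parts give, for every $N$,
\begin{equation}\label{ker}
\rho\,C_s+\frac{\rho^2}\e\big(|\delta C_s|+\tau^{3/4}|\dot C_s|\big)+\frac{\rho^3}{\e^2}\,\tau^{3/4}\big|\overline{\dot C_s}\big|\lesssim(1+m\rho)^{-N}.
\end{equation}
For $m\ge1$, the integrals of $C_s,C_s^2,C_s^3,C_s^4$ are thus of order at most
\begin{equation}\label{ints}
m^{-2},\qquad m^{-1},\qquad\ln(1/\e),\qquad1/\e .
\end{equation}
Moreover $C_s*C_s\lesssim1/m$, and $0\le C_{s'}-C_s\lesssim m$ for $0\le s'\le s$.

The kernel $R_m=m^2C_{m^2}$ is a probability kernel. By (\ref{symbol}) and dominated convergence, $m^{-3}R_m*R_m-e^{-m|x-y|}/8\pi$ tends to zero uniformly as $\e m\to0$. In particular, for small $\e m$,
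\begin{equation}\label{RR}
R_m*R_m\lesssim m^3\ \text{ everywhere},\qquad R_m*R_m\gtrsim m^3\ \text{ for }|x-y|\le2/m .
\end{equation}

\medskip\noindent\textbf{Bounds in terms of $\Delta_0$}

Fix $0<\eta<1/100$ and put
\[
\mu_0=\e^{-1/2-\eta},\qquad B=\mu_0^{1/2},\qquad\mu=\e^{-\eta}B .
\]
Note that $\e\mu^3\le1\le\e\mu^4$. We assume $|r|\le B^2$ and $0<h\le1$, and consider sufficiently large, nearly cubic tori.

A quantity is \emph{negligible} if it is $O(\e^N)$ for every $N$. We write $X\prec Y$ if $|X|\lesssim\e^{-1/N}Y+\e^N$ for every $N$, uniformly in all the parameters. All correlations are bounded by powers of $1/\e$. By (\ref{ker}), a kernel of mass $m$ can therefore be cut off at the distance $\e^{-\eta'}/m$, for any fixed $\eta'>0$, with a negligible error.

\begin{lemma}\label{harnack}
Let $u\ge0$ be bounded by a power of $1/\e$. Suppose that $|Au-H|\prec Ku$, with constants $H\ge0$ and $1\le K\le1/\e$. Then $H\prec K\min u$. For each fixed $\eta'>0$, also $u(x)\prec u(x')$ whenever $|x-x'|\le\e^{\eta'}K^{-1/2}$.
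\end{lemma}

\begin{proof}
At a minimum of $u$ we have $Au\le0$. This gives the first claim, and hence $|Au|\prec Ku$. We may take $\eta'$ small. Let $m_1=\e^{-\eta'}K^{1/2}$ and $m_2=\e^{-\eta''}m_1$, with $\eta''>0$ arbitrarily small. For both masses, the identity $u=R_mu+C_{m^2}Au$ gives $\frac12R_mu\le u\le\frac32R_mu$, up to negligible terms. Apply this twice and use (\ref{RR}). Up to negligible terms,
\[
u(x)\lesssim m_2^3\int_{|z-x|\le1/m_1}u(z)\,dz\lesssim(m_2/m_1)^3\,u(x').\qedhere
\]
\end{proof}

By (\ref{crude}), (\ref{AD}) and Lemma \ref{dom}, we can apply Lemma \ref{harnack} to $u=\Delta(\cdot,y)+\Delta_0$, with $H=hM$ and $K=1/\e$. Consequently,
\begin{equation}\label{h1}
hM\prec\Delta_0/\e,\qquad h^2\prec\Delta_0/\e^2,\qquad\Delta(z,z')\prec\Delta(x,y)+\Delta_0 ,
\end{equation}
the last bound holding when $|z-x|$ and $|z'-y|$ are $O(\e^{-\eta/2}/\mu_0)$.

We next use Gaussian integration by parts \cite{GJ}. Let colons denote Wick ordering with respect to $C=C_s$, and put
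\[
U'_z=\lambda\wk{\f_z^3}+m_s\f_z-h,\qquad m_s=\nu+3\lambda c(s)-s .
\]
For a monomial $X$ and a polynomial $F$,
\begin{equation}\label{ibp}
\av{\wk{\f_xX}\,F}=\int C(x,z)\,\big\langle\wk X\,\big(\partial F/\partial\f_z-U_z'F\big)\big\rangle\,dz ,
\end{equation}
where $\partial/\partial\f_z$ is the functional derivative. By Wick's theorem, $U_z'\wk X$ is a sum of Wick monomials in which the \emph{vertex} $z$ is contracted with $j\le3$ factors of $X$.

We call points \emph{near} if their mutual distances are $O(\e^{-\eta/2}/\mu)$.

\begin{lemma}\label{wick}
We have $M\prec B$. For even $n$, near points and $s=\mu^2$,
\[
[\wk{\f_{x_1}\cdots\f_{x_n}}]\prec B^{n-2}\Delta_0 .
\]
\end{lemma}

\begin{proof}
We first take $s=\mu_0^2$. Put $\Phi=R_{\mu_0}\f+h/\mu_0^2$ and $\tilde m=\nu+3\lambda c(s)\prec B^2$. Then
\[
-\int C(x,z)U_z'\,dz=\Phi_x-\int C(x,z)\big(\lambda\wk{\f_z^3}+\tilde m\f_z\big)\,dz .
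\]
Apply (\ref{ibp}) repeatedly, always keeping the factors $\Phi$ in $F$. Give each factor $\f$ or $\Phi$ a weight $b$, with $B\le b\lesssim\e^{-1/2}$. The weight of a term is the product of these weights and the $L^1$ norm of its coefficient. By (\ref{ints}) and H\"older's inequality, one application multiplies the weight by at most the following factors, up to logarithms.
\begin{center}
\begin{tabular}{ll}
$\f_x$ is replaced by $\Phi_x$ & $1$\\
$\f_x$ is contracted with a $\Phi$ & $B^2/b^2$\\
cubic vertex, $j=0,1,2,3$ & $b^2/\mu_0^2,\quad1/\mu_0,\quad1/b^2,\quad1/(\e b^4)$\\
linear vertex, $j=0,1$ & $1/\mu_0$
\end{tabular}
\end{center}
The first two operations reduce the number of factors $\f$. Every vertex gains at least $\e^{2\eta}$.

Stop when no $\f$ is left, or when a large fixed number of vertices has appeared. By (\ref{crude}), with $b=\e^{-1/2}$, the terms stopped for the second reason are smaller than any prescribed power of $\e$. Up to such an error, $\av{\wk{\f_{x_1}\cdots\f_{x_n}}}$ is thus a linear combination of moments of $\Phi$, with coefficients independent of $h$. Their degrees have the parity of $n$. Their points lie within $O(\e^{-\eta/2}/\mu_0)$ of the $x_i$. The first term is $\av{\Phi_{x_1}\cdots\Phi_{x_n}}$, and the others have total weight $\prec(\e^{2\eta}+B^2/b^2)b^n$.

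Now take $h=1$. By (iii), the variance of $\Phi$ is of order at most
\[
\int\frac{\mu_0^4\,d^3k}{k^2(k^2+\mu_0^2)^2}\lesssim B^2;
\]
the zero mode is negligible on a large torus, by GHS. With $b=M+B$, (ii) bounds all $L^p$ norms of $\Phi$ by $O(b)$. By GKS, $\av{\Phi^3}\ge M^3$. The identity $1=\lambda\av{\wk{\f^3}}+\tilde mM$ then gives $M^3\prec\e^{2\eta}b^3+B^2b$, so $M\prec B$. By GKS, the bounds $M\prec B$ and $\av{\Phi^2}\prec B^2$ extend to $h\le1$.

For even $n$, apply Lemma \ref{dom} to each moment of $\Phi$, and take $b=B$. We have
\[
[\Phi_y\Phi_{y'}]=(R_{\mu_0}*\Delta*R_{\mu_0})(y,y')+2hM/\mu_0^2+h^2/\mu_0^4 .
\]
Hence (\ref{h1}) gives, for arbitrary points,
\begin{equation}\label{w1}
[\wk{\f_{x_1}\cdots\f_{x_n}}]\prec B^{n-2}\big(\Delta_0+\max_{i,j}\Delta(x_i,x_j)\big).
\end{equation}

It remains to bound $\Delta$ at near points. Put
\[
u=\Delta(\cdot,y)+\Delta_0+3\lambda\Delta_0\,(C*C)(\cdot,y).
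\]
Since $[\f_x^3\f_y]=[\wk{\f_x^3\f_y}]+3c(s)\Delta(x,y)+3C(x,y)\Delta_0$, equation (\ref{AD}) becomes
\[
Au=hM-\lambda[\wk{\f_x^3\f_y}]-\tilde m\Delta-3\lambda\mu_0^2\Delta_0\,C*C .
\]
By (\ref{w1}), $|Au-hM|\prec B^2u$. Lemma \ref{harnack}, with $K=B^2$, shows that $\Delta(x,y)\prec\Delta_0$ at near points. Finally, the Wick ordering can be changed to $s=\mu^2$, because the two covariances differ by $O(B^2)$.
\end{proof}

From now on $C=C_{\mu^2}$, colons refer to this covariance, and $m_s\prec\mu^2$. Write $G_{pq}(x,y)=[\wk{\f_x^p\f_y^q}]$, so that $G_{11}=\Delta$.

\begin{lemma}\label{steps}
For near $x,y$ and a step in either variable,
\begin{align*}
\delta\Delta&\prec\e\mu\,\Delta_0,&
\delta G_{13},\ \delta G_{22},\ \delta G_{31}&\prec(\e\mu^3+\e/\rho)\Delta_0,\\
\delta G_{33}&\prec(\e\mu^5+1/\rho)\Delta_0,&
\delta_x\delta_y\Delta&\prec\e\,\Delta_0 .
\end{align*}
\end{lemma}

\begin{proof}
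By symmetry we may move $x$. Factor $\f_x-\f_{x'}$ out of $\f_x^p-\f_{x'}^p$, and apply (\ref{ibp}) to this factor, with $F=1$. The term $h$ drops out, since $\int\delta C\,dz=0$.

Let $n=p+q$. Suppose the vertex is contracted with $j_1$ factors at $x$ or $x'$ and with $j_2$ factors at $y$, and let $j=j_1+j_2$. By Lemma \ref{wick}, the remaining monomial contributes $\prec\mu^{n-2j}\Delta_0$. It contributes zero if it is a constant, so $j=2$ requires $n\ge4$, and $j=3$ requires $n=6$. By (\ref{ker}), the integral over the vertex is bounded by $\e\int\rho_{xz}^{-2-j_1}\rho_{yz}^{-j_2}dz$, cut off at the scale $1/\mu$. For $j=0,1,2,3$ this is, respectively,
\[
\prec\e/\mu,\qquad\prec\e,\qquad\prec\e/\rho,\qquad\prec1/\rho,
\]
except when $(j_1,j_2)=(2,0)$. These terms obey the stated bounds.

The exception occurs only for $p=3$, and its terms add up to
\[
-6\lambda\int\big(C(x,z)^3-C(x',z)^3\big)\,G_{1q}(z,y)\,dz .
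\]
The bracket has integral zero and is $O(\e\rho_{xz}^{-4})$. We can therefore subtract $G_{1q}(x,y)$ and join $z$ to $x$ by $O(\rho_{xz}/\e)$ steps. The result is $\prec\sup|\delta G_{1q}|$. By the case $p=1$, this is $\prec\e\mu\Delta_0$ for $q=1$, and $\prec\Delta_0\le\e\mu^5\Delta_0$ for $q=3$.

For the mixed difference, (\ref{ibp}) gives
\[
\delta_x\Delta(x,y)=-\int\delta_xC(x,z)\big(\lambda G_{31}+m_s\Delta+3\lambda\Delta_0C\big)(z,y)\,dz .
\]
A step in $y$ changes the bracket by $\prec(\e\mu^3+\e\rho_{zy}^{-2})\Delta_0$. Integration gives $(\e^2\mu^2+\e^2/\rho)\Delta_0\lesssim\e\Delta_0$.
\end{proof}

\section{The spatial array of Ginzburg-Landau chains}

\noindent\textbf{Halving one mesh}

We regard $P$ as a function of $\tau,\lambda,r,h$, and abbreviate $\dot J=\dot J(\mu^2)$. By (\ref{ker}), $\dot J(s)=2\int\dot C_sC_s\prec\tau^{-3/4}\e$ for $1\le s\le\mu^2$.

\begin{lemma}\label{flow}
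We have $\partial_\lambda P\prec\mu^2\Delta_0$ and
\[
\tau^{3/4}\big(\partial_\tau+9\lambda^2\dot J\,\partial_\lambda\big)P\prec(\e^2\mu^4+\e|r|)\,\Delta_0 .
\]
\end{lemma}

\begin{proof}
We omit the factor $\tau^{-3/4}$ from the error terms. Integrals of kernels are taken over $y$ and averaged over $x$.

For any kernel $f$,
\[
\int\dot C_sf=\int\overline{\dot C_s}\,\bar f+\int\dot C_s\,(f-\bar f).
\]
By (\ref{ker}), for $s=m^2\in[1,\mu^2]$ this gives the rule
\begin{equation}\label{rule}
f\prec Z,\quad\delta f\prec(\e/\rho+\e m)Z\quad\Longrightarrow\quad\int\dot C_sf\prec\e^2Z .
\end{equation}
The hypotheses are needed only for $\rho\le\e^{-\eta/2}/m$.

Differentiating the Gaussian measure of covariance $C$, at fixed $\nu$, gives
\[
\partial_\tau P\big|_\nu=\frac12\int\dot C(x,y)\,[U_x'U_y']-\frac32\lambda\,\dot c(\mu^2)\Delta_0 .
\]
The terms of $[U'_xU'_y]$ that contain $h$ explicitly are constant in $y$. They drop out, since $\int C\,dy=\mu^{-2}$ does not depend on $\tau$. By Wick's theorem, the rest is $F_0+CF_1+18\lambda^2C^2\Delta$, where
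\[
F_0=\lambda^2G_{33}+\lambda m_s(G_{31}+G_{13})+m_s^2\Delta,\qquad F_1=9\lambda^2G_{22}+6\lambda m_s\Delta_0 .
\]
We claim that
\[
f=F_0+C\,\big(F_1-F_1(x,x)\big)+18\lambda^2C^2(\Delta-\Delta_0)
\]
satisfies the hypotheses of (\ref{rule}) with $Z=\mu^4\Delta_0$.

For $F_0$ this follows directly from Lemmas \ref{wick} and \ref{steps}. Next, $\delta F_1\prec\Delta_0$, so $F_1-F_1(x,x)\prec(\rho/\e)\Delta_0$. Finally,
\[
2(\Delta_0-\Delta(x,y))=\Delta(x,x)-\Delta(x,y)-\Delta(y,x)+\Delta(y,y)
\]
is a sum of $O(\rho^2/\e^2)$ mixed differences, so it is $\prec(\rho^2/\e)\Delta_0$. Summing mixed differences in one variable, starting from the diagonal, gives in the same way $\delta\Delta\prec\rho\Delta_0$. The last two terms of $f$ are therefore $\prec\Delta_0/\e$, and their steps are $\prec\Delta_0/\rho$. Since $1/\e\le\mu^4$, the claim follows.

Thus, up to an error $\prec\e^2\mu^4\Delta_0$,
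\begin{equation}\label{dtau}
\partial_\tau P\big|_\nu=\Big(3\lambda^2\dot I(\mu^2)-\frac32\lambda\dot c(\mu^2)\Big)\Delta_0+\frac{\dot J}4\Big(9\lambda^2[\wk{\f^4}]+6\lambda m_s\Delta_0\Big).
\end{equation}
Put $d=c(1)-c(\mu^2)=\int_1^{\mu^2}J(s)\,ds\lesssim\mu$. By (\ref{r}), $m_s=r-3\lambda d+6\lambda^2I(1)-\mu^2$, and at fixed $r$
\begin{equation}\label{dlam}
\partial_\lambda P=-\frac14[\wk{\f^4}]+\Big(\frac32d-6\lambda I(1)\Big)\Delta_0 .
\end{equation}
This proves the first estimate.

To pass from fixed $\nu$ to fixed $r$ in (\ref{dtau}), add $\big(\frac32\lambda\dot c(1)-3\lambda^2\dot I(1)\big)\Delta_0$. Then add $9\lambda^2\dot J$ times (\ref{dlam}). The quartic terms cancel. Apart from terms $\prec\e(1+|r|)$, the coefficient of $\Delta_0$ is
\begin{equation}\label{coef}
3\lambda^2\big(\dot I(\mu^2)-\dot I(1)+3\dot Jd\big)+\frac32\lambda\big(\dot d-\mu^2\dot J\big).
\end{equation}

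To estimate it, let $K=C_s*C_s$, so that $K(x,x)=J(s)$. From $\partial_sC_s=-K$ we get
\begin{align*}
\partial_s\dot J(s)&=-6\int\dot C_sK,\\
\partial_s\dot I(s)+3J(s)\dot J(s)&=-3\int\dot C_s\,\big(2C_s\,(K-J(s))+C_s*C_s^2+C_s^2*C_s\big),
\end{align*}
where $C_s^2$ is the pointwise square. By (\ref{ker}), $K\prec1$ and $\delta K\prec\e$, so $K-J(s)\prec\rho$. Also $C_s*C_s^2\prec1$, and its steps are $\prec\e/\rho$. Rule (\ref{rule}), with $Z=1$, shows that both right sides are $\prec\e^2$.

Integrating over $s$ gives first $\dot J(s)-\dot J\prec\e^2\mu^2$, and then
\[
\dot d-\mu^2\dot J\prec\e+\e^2\mu^4,\qquad\dot I(\mu^2)-\dot I(1)+3\dot Jd\prec\e^2\mu^3 .
\]
Hence (\ref{coef}) is $\prec\e^2\mu^4$.
\end{proof}

\medskip\noindent\textbf{The limit of the critical mass}

We now prove Theorem \ref{thm}, in four steps.

\emph{Step 1: comparison of two lattices.} By (\ref{SD}), (ii) and (iii), in infinite volume and for every $h>0$,
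\[
3\lambda M^2\ge-\nu-3\lambda c(0)\ge-r-O(\ln(1/\e)).
\]
So $r_c\ge-O(\ln(1/\e))$. Lemma \ref{crit}(a) at $r=0$, $h=1$, together with Lemma \ref{wick}, bounds $r_c$ from above by a quantity $\prec\e^{-1/2-\eta}$, for every $\eta$. Thus $|r_c|\le B^2/2$ for small $\e$, and Lemma \ref{flow} is available near the critical point.

Suppose that along a curve $\lambda(\tau)$, for some small $\gamma\ge\e$,
\begin{equation}\label{char}
|dP/d\tau|\le\tfrac14\tau^{-3/4}\big(\gamma|\partial_rP|+\e^{300}\big).
\end{equation}
Let $P$ and $P'$ refer to the two ends, $\cL$ and $\cL'$. Integrate along the curves $r\mp\gamma\tau^{1/4}$ and take the thermodynamic limit. This gives
\begin{equation}\label{comp}
P'(r-\gamma,h)\ge P(r,h)-\e^{300},\qquad P(r-\gamma,h)\ge P'(r,h)-\e^{300}.
\end{equation}
Take $h=\e^{201}$ and $r=r_c-\e^2$. Lemma \ref{crit}(a) gives $P(r,h)\ge h\e/2$, so $P'(r-\gamma,h)>h^{21/20}$. Lemma \ref{crit}(b) then gives $r_c'\ge r_c-2\gamma$. By symmetry,
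\begin{equation}\label{shift}
|r_c-r_c'|\le2\gamma .
\end{equation}

\emph{Step 2: continuous chains.} Fix small $a_2,a_3$ and let $a_1\to0$. The counterterms converge, by dominated convergence in momentum space. For finitely many chains, $P$ converges by the Trotter formula. Removing the ferromagnetic terms that join $n\times n$ blocks of chains changes the free energy density by $O(1/n)$, uniformly in $a_1$, by GKS and (\ref{crude}). So the infinite volume $P$ converges as well.

Part (a) of Lemma \ref{crit} now gives $\limsup r_c(a_1)\le r_c(0)$. If $r<r_c(0)$, the hypothesis of part (b) holds for any fixed small $h$, once $a_1$ is small enough. Therefore
\begin{equation}\label{trot}
r_c(a_1,a_2,a_3)\to r_c(0,a_2,a_3).
\end{equation}

\emph{Step 3: existence and universality of the limit.} Keep $\lambda=1$. The two estimates of Lemma \ref{flow} give (\ref{char}) with $\gamma=\e^{1/3}$. Halve the largest mesh repeatedly. This preserves our assumption on the meshes, and three halvings at least halve $\e$. By (\ref{shift}), the critical masses converge to a limit $r_*(\cL)$, and $r_c(\cL)=r_*(\cL)+O(\e^{1/3})$.

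For every small $t$, the sequence passes through a lattice whose meshes all lie in $(t/2,t]$. So $r_*(\cL)$ depends only on the classes of $a_1,a_2,a_3$ modulo powers of $2$. Choose $a_2,a_3$ in $(t/2,t]$ and let $a_1\to0$ within its class. By (\ref{trot}),
\[
r_*(\cL)=r_c(0,a_2,a_3)+O(t^{1/3}).
\]
The first term on the right does not involve the class of $a_1$. Letting $t\to0$ shows that $r_*(\cL)$ is independent of that class. By permutation symmetry it is a constant $r_*$.

\emph{Step 4: the rate.} Dilating lengths by $\lambda$ maps the model with coupling $\lambda$ on $\cL$ to the model with coupling $1$ on $\lambda\cL$. Since $c'(s)$ and $I'(s)$ are bounded for $1/4\le s\le4$,
\begin{equation}\label{dil}
r_c(\cL,\lambda)=\lambda^2r_c(\lambda\cL,1)+O(|\lambda-1|).
\end{equation}
In particular, all these critical masses are bounded.

Repeat the halvings, starting from $\lambda=1$, but now let $\lambda$ follow the equation $\dot\lambda=9\lambda^2\dot J$. For bounded $r$, Lemma \ref{flow} gives (\ref{char}) with $\gamma=\e^{1-7\eta}$, because $\e^2\mu^4=\e^{1-6\eta}$. Each halving changes $\lambda$ by $\prec\e$. Summing the two geometric series, the $k$-th lattice satisfies, uniformly in $k$,
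\[
\lambda_k=1+O(\e^{1-\eta}),\qquad r_c(\cL_k,\lambda_k)=r_c(\cL,1)+O(\e^{1-7\eta}).
\]
Use (\ref{dil}) and let $k\to\infty$. By Step 3, $r_c(\lambda_k\cL_k,1)\to r_*$, so $r_c(\cL,1)=r_*+O(\e^{1-7\eta})$. Since $\eta$ is arbitrary, this proves Theorem \ref{thm} for positive meshes. The case $a_1=0$ follows from (\ref{trot}). \qed

\medskip
The constant $r_*$ is also the critical point of the continuum free energy. Let $P_*$ be any pointwise limit of $P$ along a subsequence of the lattices $\cL_k$ of Step 3, and let $\e_k$ be their largest meshes. For $r<r_*$, Lemma \ref{crit}(a) gives $P_*\ge\frac h2\sqrt{r_*-r}$. For $r>r_*$, summing (\ref{comp}) and using Lemma \ref{crit}(b) gives $P_*\le2h^{21/20}$ at $h=\e_k^{201}$, for large $k$. By convexity in $h$, the spontaneous magnetization then vanishes.

\medskip\noindent\textbf{Evaluation of the critical temperature}

Consider the lattice (\ref{scale}). Integration over $k_1$ gives $c(0)=w/\e$. For $|k|\le1/\e$, the lattice propagator differs from the continuum one by $O(\e^2)$. In the convergent integrals $c(0)-c(1)$ and $\int C_1^2\,(C_1*C_1)$, momenta beyond $1/\e$ contribute $O(\e)$. Both integrals therefore equal their continuum values up to $O(\e)$.

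In the continuum, $C_1=e^{-|x|}/(4\pi|x|)$ and $C_1*C_1=e^{-|x|}/8\pi$, and the two values are $1/4\pi$ and $1/96\pi^2$. By scaling, $dI(1)/d\ln\e=-6\int C_1^2\,(C_1*C_1)$. Hence, for a lattice constant $s_0$,
\begin{equation}\label{cI}
c(1)=\frac w\e-\frac1{4\pi}+O(\e),\qquad I(1)=\frac{\ln(1/\e)}{16\pi^2}+s_0+O(\e).
\end{equation}

\begin{theorem}
The critical temperature of the array (\ref{H}) satisfies (\ref{main}), with
\begin{equation}\label{kappa}
\kappa=\ln(3w)+2\pi+16\pi^2s_0+\frac{8\pi^2}3\,r_* .
\end{equation}
\end{theorem}

\begin{proof}
Put $\xi=\sqrt D/T$, so that $1/\e=D\xi$ and $\nu=-D\xi^2$. For $\xi$ close to $3w$, equations (\ref{r}) and (\ref{cI}) give
\[
r=D\xi(3w-\xi)-\frac3{8\pi^2}\ln(D\xi)-\frac3{4\pi}-6s_0+O(1/D).
\]
Substituting $\xi=3w-(\ln D+\kappa+t)/(8\pi^2wD)$, with $|t|\le1$, we find
\[
r=r_*+\frac{3t}{8\pi^2}+O(D^{-1}\ln^2D).
\]
By Theorem \ref{thm}, for large $D$ the array is ordered at $t=-D^{-1+\eta}$ and disordered at $t=D^{-1+\eta}$. So $T_c$ lies between the two corresponding temperatures.
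\end{proof}

The same calculation applies to the cubic lattice. Consider the action $\sum[\frac12(\nabla\psi)^2+\frac12\hat\nu\psi^2+\frac14g\psi^4]$ on $\mathbb Z^3$, which corresponds to $\e=g$ and $\hat\nu=g^2\nu$. Let $w_3$ be the massless Green function of $\mathbb Z^3$ at the origin, and let $s_3$ be the analogue of $s_0$. Then
\begin{equation}\label{cubic}
\hat\nu_c=-3w_3g+\frac{3g^2}{8\pi^2}\ln\frac1g+\Big(r_*+\frac3{4\pi}+6s_3\Big)g^2+O(g^{3-\eta}),
\end{equation}
with the same constant $r_*$.

\section{Conclusions}

We have determined the true critical temperature of a spatial array of Ginzburg-Landau chains at strong coupling, up to a relative error $O(D^{-2+\eta})$. The expansion contains Gaussian lattice constants and one non-perturbative number, $r_*$. This number is the same for continuous chains, for the cubic lattice, and for all the rectangular lattices of Section 2.

Theorem \ref{thm} and equation (\ref{cubic}) justify, for the scalar nearest neighbor model, the continuum extrapolation of the critical mass used in numerical work. The corrections calculated in \cite{Okuda} indicate that the exponent $1$ in the rate cannot be increased. We have not proved this, and we have not evaluated $r_*$. Planar arrays and weak inter-chain coupling are not treated here.

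\end{document}
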